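\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\CM}{\lambda_{\mathrm{CM},\pi}}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
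\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}

\title{K-semistability and ampleness of CM line bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Hattori proved that the CM line bundle is ample on maximally varying projective families of specially K-stable klt pairs. We prove that K-semistability is enough when the fibers are minimal models, with any polarization $L$, and more generally when $K+\Delta+\alpha L$ is ample, where $\alpha$ is the $\alpha$-invariant. For the remaining fibers, uniform K-stability is enough. Examples show that the condition on $\alpha$ is optimal. We also obtain a sharp lower bound for the CM degree in terms of the volume of the relative log canonical divisor.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Stability and the CM line bundle}
Odaka's K-moduli conjecture \cite{Oda} asks for a moduli space of K-polystable polarized varieties on which the CM line bundle is ample. Ampleness is known when the polarization is log canonical \cite{KP,PX} or log anticanonical \cite{CP,XZ,LXZ}. For smooth fibers with cscK metrics, positivity comes from the Weil--Petersson form of Fujiki--Schumacher \cite{FS}. By Trusiani's solution of the uniform Yau--Tian--Donaldson conjecture \cite{Tru}, this covers uniformly K-stable manifolds.

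For singular fibers and general polarizations, the closest result to ours is due to Hattori \cite[Theorem 1.1]{Hat}. It gives ampleness for maximally varying projective families of \emph{specially} K-stable klt pairs. This means that $H=K+\Delta+\delta L$ is ample, where $\delta$ is the $\delta$-invariant, and that the fiber is uniformly $\mathrm{J}^H$-stable. Hattori later treated the K-moduli of good minimal models of Kodaira dimension one \cite{Hat3}.

In all these ampleness theorems the fibers are K-polystable. From geometric invariant theory and from the Fano case, one expects semistability to give nefness and no more, since S-equivalent fibers should be identified. We show that for a large class of pairs semistability already gives ampleness.

\subsection{Main results}
The terminology is fixed in Section \ref{sec-pre}.

\begin{thm}\label{thm-main}
Let $\pi\colon(X,\Delta,L)\to S$ be a polarized klt family over a normal projective variety which contains no isotrivial curve. Suppose that every closed fiber is {\rm K}-semistable and satisfies at least one of the following conditions.
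\begin{enumerate}[\rm(a)]
\item $K_{X_s}+\Delta_s+\alpha(X_s,\Delta_s,L_s)L_s$ is ample.
\item $(X_s,\Delta_s,L_s)$ is uniformly {\rm K}-stable.
\end{enumerate}
Then $\CM$ is ample. In particular, $\CM$ is ample if all fibers are {\rm K}-semistable and $K_{X/S}+\Delta$ is $\pi$-nef.
\end{thm}

Special K-stability implies (b) by \cite[Corollary 3.21]{Hat2}, so this contains Hattori's theorem. Our hypothesis on curves is maximal variation on every subvariety of $S$. The hypothesis in \cite{Hat} has to be read in the same way, since otherwise one could blow up a point of $S$.

Our main interest is in case (a), where the fibers need not be K-polystable. Behind it is the following inequality, in which no stability threshold appears. Let $n$ be the dimension of the fibers and put $\kappa=(K_{X_s}+\Delta_s)\cdot L_s^{n-1}/L_s^n$.

\begin{thm}\label{thm-sharp}
Let $\pi\colon(X,\Delta,L)\to C$ be a polarized fibration over a curve whose very general fiber is klt and {\rm K}-semistable. If $\kappa>0$, then
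\[
\deg\CM\ \ge\ \kappa^{-n}\vol(K_{X/C}+\Delta).
\]
Consequently, let $\pi$ be a polarized klt family over a normal projective variety $S$ with {\rm K}-semistable fibers, $K_{X/S}+\Delta$ $\pi$-nef and $\kappa>0$. Then
\[
\CM-\kappa^{-n}\pi_*(K_{X/S}+\Delta)^{n+1}
\]
is nef.
\end{thm}

The last class vanishes if $K_{X/S}+\Delta=\kappa L$, so the constant is sharp. Thus, on a family of canonically polarized pairs, the log canonical polarization has the least CM degree among all K-semistable polarizations with $\kappa=1$.

The fibers need not be minimal if variation is measured birationally.

\begin{thm}\label{thm-bir}
Let $\pi\colon(X,\Delta,L)\to S$ be a polarized klt family of maximal birational variation over a normal projective variety. Suppose that a very general fiber is {\rm K}-semistable and that $K_{X_s}+\Delta_s+\alpha(X_s,\Delta_s,L_s)L_s$ is big on it. Then $\CM$ is big.
\end{thm}

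By \cite{BDPP}, the bigness hypothesis holds whenever $X_s$ is not uniruled. Finally, we determine how far the hypotheses can be relaxed.

\begin{thm}\label{thm-ex}
For each of the following properties, there is a non-isotrivial polarized klt family of surfaces over $\PP^1$ which has it.
\begin{enumerate}[\rm(1)]
\item Every fiber is {\rm K}-semistable but not {\rm K}-polystable, with $K_{X_s}+\Delta_s$ ample.
\item Every fiber is {\rm K}-semistable with $K_{X_s}+\Delta_s+\alpha(X_s,\Delta_s,L_s)L_s$ nef, and $\deg\CM=0$.
\item Every fiber is {\rm K}-semistable with $K_{X_s}+\Delta_s$ big, and $\deg\CM=0$.
\item $K_{X_s}+\Delta_s$ is ample on every fiber, and $\deg\CM<0$.
\end{enumerate}
\end{thm}

By (1), case (a) of Theorem \ref{thm-main} applies to pairs outside the scope of Odaka's conjecture. By (2) and (3), the word ``ample'' in (a) cannot be replaced by ``nef'' or by ``big''. By (2), $\alpha$ cannot be replaced by any larger number, and in particular not by $\delta\ge\frac{n+1}{n}\alpha$ (see \cite{BlJ}). By (3), Theorem \ref{thm-bir} needs birational variation. By (4), K-semistability cannot be dropped. We do not treat non-proper bases.

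\subsection{Outline of the proof}
The main step compares the CM degree with the same expression evaluated on the movable part of $L-tF$, where $F$ is a fiber. It can be viewed as an analogue for families of the slope inequality of Ross--Thomas \cite{RT}.

\begin{thm}\label{thm-slope}
Let $\pi\colon(X,\Delta,L)\to C$ be a polarized fibration over a curve. Suppose that a very general fiber is klt, has volume $v$, and satisfies $M^{\NA}\ge\sigma J^{\NA}$ for some $\sigma\ge0$. Put $L_t=L-tF$ and $\tau=\sup\{t\mid L_t\text{ is big}\}$. Then
\begin{align}
\deg\CM&\ge(n+1)\langle L_t^n\rangle\cdot(K_{X/C}+\Delta)-n\kappa\vol(L_t)\quad\text{for all }t<\tau,\label{eq-slope}\\
\deg\CM&\ge\sigma\bigl((n+1)v\tau-L^{n+1}\bigr).\label{eq-norm}
\end{align}
\end{thm}

To prove this, we take the filtration induced on a fiber by $L-\epsilon(K_{X/C}+\Delta)$, truncate it at level $t$, and approximate it by a test configuration. We then add $\epsilon$ times the log canonical divisor and pass to the ample model. The result is a test configuration for the original polarization, so K-semistability applies to it. Weak positivity bounds its volume from above, and letting $\epsilon\to0$ gives the theorem.

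The freedom to choose $t$ is the source of strict positivity. If $K_{X/C}+\Delta$ is big, the first term on the right of \eqref{eq-slope} is at least a positive multiple of $\vol(L_t)^{n/(n+1)}$, so it dominates the second as $t\to\tau$. In general we apply this argument to an adjoint divisor, whose volume we bound from below by an ampleness lemma.

The use of filtrations induced by a family comes from \cite{CP,XZ,Hat}. Moving a test configuration in the direction of its log canonical divisor goes back to Li--Xu \cite{LX}; see also the log discrepancy models of Darvas--Zhang \cite{DZ}. The ampleness lemma is Koll\'ar's \cite{Kol}, in the form developed in \cite{KP,XZ}.

\section{Preliminaries}\label{sec-pre}

We work over $\C$. Fibers have dimension $n\ge1$, and $N:=n+1$. Integers $m$ which multiply $\Q$-divisors are taken sufficiently divisible.

\subsection{K-stability}
Let $(Z,\Delta_Z)$ be a projective klt pair of dimension $n$ with an ample $\Q$-line bundle $L_Z$. Put $v=L_Z^n$ and $\kappa=(K_Z+\Delta_Z)\cdot L_Z^{n-1}/v$. For a prime divisor $E$ over $Z$, let $A(E)=A_{(Z,\Delta_Z)}(E)$ be its log discrepancy and let $T(E)=\sup\{\ord_ED\mid D\in|L_Z|_\Q\}$. The $\alpha$-invariant is $\alpha=\inf_EA(E)/T(E)$. It is positive \cite{BlJ}.

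Test configurations $(\cX,\cL)$ are normal, relatively ample and compactified over $\PP^1$. Let $z$ be the coordinate of $\PP^1$. Let $\cG_m^j\subset H^0(Z,mL_Z)$ consist of those $s$ for which $z^{-j}s$ is regular along $\cX_0$ as a section of $m\cL$. Then
\[
H^0(\cX,m\cL)=\bigoplus_{j\ge0}z^{-j}\cG_m^j.
\]
Put $\lambda_{\max}=\sup\{j/m\mid\cG_m^j\ne0\}$ and $K^{\log}_\cX=K_{\cX/\PP^1}+\Delta_\cX+\cX_{0,\mathrm{red}}-\cX_0$, where $\Delta_\cX$ is the closure of $\Delta_Z\times\mathbb{G}_m$. As in \cite{BHJ}, but without dividing by $v$, set
\[
M^{\NA}=K_\cX^{\log}\cdot\cL^n-\frac{n\kappa}{N}\cL^N,\qquad J^{\NA}=v\lambda_{\max}-\frac{\cL^N}{N}\ge0.
\]
The polarized pair is \emph{K-semistable} if $M^{\NA}\ge0$ for all test configurations. It is \emph{uniformly K-stable} if $M^{\NA}\ge\sigma J^{\NA}$ for all test configurations and a fixed $\sigma>0$. These notions agree with those of \cite{Hat} by \cite[Proposition 7.8]{BHJ}.

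\subsection{Volumes and nef vector bundles}
On a projective variety of dimension $N$, the volume is of class $C^1$ on the big cone, and its derivative at $D$ in the direction $G$ is $N\langle D^n\rangle\cdot G$ \cite[Theorem A]{BFJ}. As $\vol^{1/N}$ is homogeneous and superadditive, for big $D$ and $G$ we have
\begin{equation}\label{eq-KT}
\langle D^n\rangle\cdot D=\vol(D),\qquad\langle D^n\rangle\cdot G\ge\vol(G)^{1/N}\vol(D)^{n/N}.
\end{equation}

Let $C$ be a smooth projective curve of genus $g$ and let $p_0\in C$. A vector bundle on $C$ is nef if it contains a nef subsheaf of the same rank. Symmetric powers of nef bundles are nef. If $\cE$ is nef, then $\cE(2gp_0)$ is globally generated. We use the following form of weak positivity, which extends results of Campana and Fujino.

\begin{thm}[{\cite[Theorem D]{DM}}]\label{thm-wp}
Let $f\colon Y\to C$ be a surjective morphism with connected fibers from a smooth projective variety. Let $\Gamma$ be a $\Q$-divisor with simple normal crossing support and coefficients in $[0,1]$. If $D$ is a Cartier divisor with $D\sim_\Q l(K_{Y/C}+\Gamma)$ for some $l\in\Z_{>0}$, then $f_*\cO_Y(D)$ is nef.
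\end{thm}

\subsection{Polarized families and the CM line bundle}
\begin{de}
A \emph{polarized klt family} $\pi\colon(X,\Delta,L)\to S$ consists of a flat projective morphism of normal varieties with normal connected fibers, an effective $\Q$-divisor $\Delta$ whose support contains no fiber, and a $\pi$-ample $\Q$-line bundle $L$. We require that $K_{X/S}+\Delta$ is $\Q$-Cartier and that all fibers $(X_s,\Delta_s)$ are klt.

A curve in $S$ is \emph{isotrivial} if the polarized pairs over its general points are isomorphic to each other. It is \emph{birationally isotrivial} if the varieties over its general points are birational to each other. The family has \emph{maximal (birational) variation} if no (birationally) isotrivial curve passes through a very general point.
\end{de}

The CM line bundle is
\[
\CM=\pi_*\bigl(N(K_{X/S}+\Delta)\cdot L^n-n\kappa L^N\bigr).
\]
Polarized klt families and $\CM$ are compatible with base change to normal varieties \cite[\S\S2--3]{Hat}.

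A \emph{polarized fibration over a curve} is a surjective morphism $\pi\colon X\to C$ with connected fibers from a normal projective variety to a smooth curve, together with an effective $\Q$-divisor $\Delta$ such that $K_X+\Delta$ is $\Q$-Cartier and a $\pi$-ample $\Q$-line bundle $L$. Nothing is required of the special fibers. We define $\deg\CM$ by the same formula.

A family is defined over a countable algebraically closed field $k_0\subset\C$. The closed points of the base lying over the generic point of its $k_0$-model are permuted transitively by $\mathrm{Aut}(\C/k_0)$. Therefore very general fibers have the same $\alpha$-invariant, and they satisfy $M^{\NA}\ge\sigma J^{\NA}$ for the same values of $\sigma$.

\section{The filtration induced by a family over a curve}\label{sec-filt}

In Sections \ref{sec-filt} and \ref{sec-deg}, $\pi\colon(X,\Delta,L)\to C$ is a polarized fibration over a curve of genus $g$ with klt general fiber. Fix $p_0\in C$ and write
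\[
F=\pi^*p_0,\qquad K=K_{X/C}+\Delta,\qquad L_t=L-tF.
\]
Let $\tau$ be as in Theorem \ref{thm-slope}, and let $(Z,\Delta_Z,L_Z)$ be a very general fiber. We only use linear systems of rational combinations of $L$, $K$ and $F$. There are countably many of these, so $Z$ is general with respect to all of them.

For such a combination $M$ and $j\in\Z$, put
\[
\cF^jH^0(Z,mM_Z)=\mathrm{Image}\bigl(H^0(X,mM-jF)\to H^0(Z,mM_Z)\bigr).
\]
This filtration is decreasing and multiplicative. Up to a bounded shift, it is the Harder--Narasimhan filtration used in \cite{XZ,Hat}. We also put
\[
V_t(M)=\vol(M)-\vol(M-tF).
\]

\begin{lem}\label{lem-count}
For $t\ge0$ we have
\[
V_t(M)=\lim_{m\to\infty}\frac{N!}{m^N}\sum_{0\le j\le mt}\dim\cF^jH^0(Z,mM_Z).
\]
In particular, $0\le\langle L_t^n\rangle\cdot F\le v$ for all $t<\tau$.
\end{lem}

\begin{proof}
Let $\mathcal R=\pi_*\cO_X(mM)$ and $h_j=h^0(\mathcal R(-jp_0))$. Let $\cE_j\subset\mathcal R(-jp_0)$ be the saturation of the subsheaf generated by global sections. It is nef, and its rank is $\dim\cF^j$. Evaluate at $p_0$ the sections of $\cE_j$, and those of the globally generated bundle $\cE_j(2gp_0)$. This gives
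\[
h_j-h_{j+1}\le\rk\cE_j\le h_{j-2g}-h_{j-2g+1}.
\]
Now sum over $j$, using $0\le h_i-h_{i+1}\le\rk\mathcal R=O(m^n)$. The last assertion follows by differentiation, since $\dim\cF^jH^0(Z,mL_Z)\le h^0(Z,mL_Z)$.
\end{proof}

\begin{lem}\label{lem-lift}
Let $G$ be a Cartier divisor on $X$ with $|G|\ne\emptyset$, and let $\mathfrak b$ be the restriction of its base ideal to a general fiber $Z$. Let $\gamma\in(0,1]\cap\Q$ and $l\in\Z_{>0}$, and let $D\sim_\Q l(K+\gamma G)$ be a Cartier divisor.
\begin{enumerate}[\rm(1)]
\item Suppose that $s\in H^0(Z,D_Z)$ satisfies $\ord_Es\ge l(\gamma\ord_E\mathfrak b-A(E))$ for every prime divisor $E$ over $Z$. Then $s$ extends to a section of $D+2gF$.
\item If $(Z,\Delta_Z+\gamma\mathfrak b)$ is lc, then $\pi_*\cO_X(D-\Lambda)$ is nef for every integral Weil divisor $0\le\Lambda\le l\Delta$.
\end{enumerate}
\end{lem}

\begin{proof}
In case (1) put $\Lambda=0$. Let $\mu\colon Y\to X$ be a log resolution of $(X,\Delta)$ and $|G|$. Write $\mu^*|G|=|G'|+G''$ with $G'$ a general member of the free part. Let $\Lambda'$ be the strict transform of $\Lambda$, and define $\Gamma=\sum c_i\Gamma_i$ by
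\[
K_Y+\Gamma=\mu^*(K_X+\Delta)+\gamma(G'+G'')-\tfrac1l\Lambda'.
\]
Put $R^+=\sum_{c_i>1}\lceil l(c_i-1)\rceil\Gamma_i$ and $R^-=\sum_{c_i<0}\lceil-lc_i\rceil\Gamma_i$. The divisor $R^-$ is $\mu$-exceptional, and $\Gamma-(R^+-R^-)/l$ has coefficients in $[0,1]$. By Theorem \ref{thm-wp},
\[
\cE=(\pi\mu)_*\cO_Y(\mu^*D-\Lambda'-R^++R^-)\subset\pi_*\cO_X(D-\Lambda)
\]
is nef. In case (2), $R^+$ is vertical. Hence the two sheaves have the same rank, and (2) follows.

In case (1), $R^+$ has no component in common with $G'$, because $\gamma\le1$. On the fiber of $Y$ over $Z$, a component $E$ of $R^+$ therefore has coefficient $\lceil l(\gamma\ord_E\mathfrak b-A(E))\rceil$. By generic base change, $s$ lies in the fiber of $\cE$. It extends because $\cE(2gp_0)$ is globally generated.
\end{proof}

The next definition is a version of the log canonical slope of \cite{XZ}.

\begin{de}
Let $a\in\Q_{>0}$. For $u\in\Q$, let $\mathfrak a_k(u)$ be the base ideal of $\cF^{ku}H^0(Z,kL_Z)$. We call $u$ \emph{$a$-admissible} if $\mathfrak a_k(u)\ne0$ and $(Z,\Delta_Z+\frac ak\mathfrak a_k(u))$ is lc for some $k$. The same then holds for all multiples of $k$. Let $\tau_a\le\tau$ be the supremum of the $a$-admissible numbers.
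\end{de}

\begin{lem}\label{lem-adm}
Let $\alpha=\alpha(Z,\Delta_Z,L_Z)$. If $a\le\alpha$, then $\tau_a=\tau$. For any $a$,
\[
Nv(\tau-\tau_a)\le(2a/\alpha)^n(Nv\tau-L^N).
\]
\end{lem}

\begin{proof}
For rational $u<\tau$ we have $\mathfrak a_k(u)\ne0$ for divisible $k$. So the first assertion follows from the definition of $\alpha$.

The second assertion is unchanged if we add a rational multiple of $F$ to $L$. Taking $L$ ample, Lemma \ref{lem-count} shows that $Nv\tau-L^N\ge0$. Let $u<\tau$ be rational and not $a$-admissible. It suffices to prove the inequality with $u$ in place of $\tau_a$. We may assume that $L$ is ample and $u>0$.

The graded sequence $\mathfrak a_\bullet(u)$ has log canonical threshold at most $a$. This threshold equals $\inf_EA(E)/\ord_E(\mathfrak a_\bullet(u))$ by \cite[Lemma 1.7]{BlJ}. Hence there is $E$ with
\[
x:=\ord_E(\mathfrak a_\bullet(u))\ge\frac{A(E)}{2a}\ge\frac{\alpha}{2a}T(E).
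\]
All elements of $\cF^{mu}H^0(Z,mL_Z)$ vanish to order at least $mx$ along $E$, and $x\le T(E)$. An Okounkov body of $L_Z$ for a flag starting with $E$ projects onto $[0,T(E)]$. By convexity, its part over $[0,x]$ contains a copy of the whole body scaled by $x/T(E)$. Thus $\vol(L_Z-xE)\le v(1-(\alpha/2a)^n)$. Now Lemma \ref{lem-count} gives
\[
L^N=V_\tau(L)\le Nvu+Nv(\tau-u)\bigl(1-(\alpha/2a)^n\bigr),
\]
which is the required inequality.
\end{proof}

\section{Lower bounds for the CM degree}\label{sec-deg}

We begin with a construction which uses no stability assumption.

\begin{prop}\label{prop-tc}
Let $t,\epsilon\in\Q_{>0}$, and suppose that $L$ and $M=L-\epsilon K$ are ample on $X$. Then there is a test configuration $(\cX,\cL)$ for $(Z,L_Z)$ such that, with $y=\cL^N$,
\begin{gather}
0<\lambda_{\max}\le t,\qquad0<y\le V_{\lambda_{\max}}(L),\label{eq-upper}\\
V_t(M)-\epsilon^2\le y\Bigl(1-\frac{\epsilon n\kappa}{N}-\frac{\epsilon M^{\NA}(\cX,\cL)}{y}\Bigr)^N.\label{eq-lower}
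\end{gather}
Moreover, the expression in the large parentheses is nonnegative.
\end{prop}

\begin{proof}
\emph{Step 1. Approximation of the truncated filtration.}
Let $Z_0=Z\times\{0\}\subset Z\times\PP^1$. We omit pullbacks from $Z$ in the notation. For divisible $r$, the spaces
\[
W_r=\bigoplus_{j=0}^{rt}z^{-j}\cF^jH^0(Z,rM_Z)\subset H^0\bigl(Z\times\PP^1,r(M_Z+tZ_0)\bigr)
\]
form a graded linear series. Its volume is $V_t(M)$ by Lemma \ref{lem-count}. For large $r$, Serre vanishing gives $\cF^1H^0(Z,rM_Z)=H^0(Z,rM_Z)$. Then $W_r$ defines a birational map and has no base points outside $Z_0$.

Let $\rho\colon\cY\to Z\times\PP^1$ be a $\mathbb G_m$-equivariant log resolution of $W_r$ and of the lc pair $(Z\times\PP^1,\Delta_Z\times\PP^1+Z_0)$. Let $r\cM$ be the free part of $\rho^*W_r$. Thus
\[
\cM=M_Z+D_1,\qquad\tfrac1r\cY_0\le D_1\le t\cY_0.
\]
For a birational graded linear series, the normalized self-intersections of the free parts converge to the volume \cite[Theorem 3.5]{LM}. So we can fix $r$ with
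\begin{equation}\label{eq-fujita}
\cM^N\ge V_t(M)-\epsilon^2.
\end{equation}

\emph{Step 2. The ample model.}
Since $(Z,\Delta_Z)$ is klt, we can write
\[
K_\cY+\Gamma=\rho^*(K_{Z\times\PP^1}+\Delta_Z\times\PP^1+Z_0)+D_2.
\]
Here $D_2$ is effective and exceptional, and $\Gamma$ is an invariant simple normal crossing boundary with $\lfloor\Gamma\rfloor=\cY_{0,\mathrm{red}}$. Put
\[
\cD=\cM+\epsilon(K_{\cY/\PP^1}+\Gamma-\cY_0)=L_Z+D_1+\epsilon D_2.
\]
For small rational $\eta>0$ and general $\cM'\in|\cM/\epsilon|_\Q$, the pair $(\cY,\Gamma-\eta\cY_0+\cM')$ is klt. Over $\PP^1$, its log canonical divisor is big and $\Q$-linearly equivalent to $\cD/\epsilon$. By \cite[Theorem 1.2]{BCHM}, $\cD$ has an ample model $\psi\colon\cY\dashrightarrow\cX$ over $\PP^1$. It is a birational contraction, and it is equivariant because it is the Proj of the relative section ring. Over $\PP^1\setminus\{0\}$ that ring is the section ring of $L_Z$. Hence $(\cX,\cL)$, with $\cL=\psi_*\cD$, is a test configuration for $(Z,L_Z)$, and
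\[
\psi_*\cM=\cL-\epsilon K_\cX^{\log},\qquad H^0(\cX,m\cL)=H^0(\cY,m\cD).
\]

The bounds on $D_1$ show that $\cG_m^j=H^0(Z,mL_Z)$ for $j\le m/r$, and that $\cG_m^j=0$ for $j>mt$. So $0<\lambda_{\max}\le t$, and the direct image of $m\cL$ on $\PP^1$ is an ample bundle. It follows that $\cL$ is ample and $y>0$. On a common resolution of $\cY$ and $\cX$, the projection formula and the Khovanskii--Teissier inequality give
\[
y-\epsilon K_\cX^{\log}\cdot\cL^n=\cM\cdot\cL^n\ge(\cM^N)^{1/N}y^{n/N}.
\]
With \eqref{eq-fujita}, this proves \eqref{eq-lower} and the last assertion.

\emph{Step 3. Extension of sections.}
Fix $u\in[0,t]\cap\Q$. We claim that, for sufficiently divisible $m$,
\begin{equation}\label{eq-incl}
\cG_m^{mu}\subset\cF^{mu-2g}H^0(Z,mL_Z).
\end{equation}
Take a basis $\{z^{-j_i}s_i\}$ of $W_r$, and let $0\ne s\in\cG_m^{mu}$. For a prime divisor $E$ over $Z$ and $b\in\Q_{>0}$, consider the divisorial valuation
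\[
w\Bigl(\sum f_jz^j\Bigr)=\min_j(\ord_Ef_j+bj)
\]
on $Z\times\PP^1$. Its log discrepancy with respect to $\Delta_Z\times\PP^1+Z_0$ is $A(E)$. As $(\cY,\Gamma)$ is lc, we get $w(D_2)\le A(E)$. By construction, $rw(D_1)=\max_i(bj_i-\ord_Es_i)$. Since $z^{-mu}s$ is a section of $m\cD$, we have $w(z^{-mu}s)+mw(D_1+\epsilon D_2)\ge0$. Therefore
\[
\frac{\ord_Es}{m}+\epsilon A(E)\ge\min_i\Bigl\{\frac{\ord_Es_i}{r}+b\Bigl(u-\frac{j_i}{r}\Bigr)\Bigr\}.
\]
By linear programming duality, the supremum of the right side over $b$ is the minimum of $\sum\theta_i\ord_E(s_i)/r$ on the rational polytope
\[
\Pi=\Bigl\{\theta\ \Bigm|\ \theta_i\ge0,\ \sum\theta_i=1,\ \sum\theta_ij_i\ge ru\Bigr\}.
\]
In particular $\Pi\ne\emptyset$.

Choose a divisible $k\ge1/\epsilon$ such that $ku\in\Z$ and $k\theta/r$ is integral for each vertex $\theta$ of $\Pi$. This choice does not depend on $m$, $s$ or $E$. For each vertex, $\prod s_i^{k\theta_i/r}$ lies in $\cF^{ku}H^0(Z,kM_Z)$. If $\mathfrak b$ is the base ideal of this space, we conclude that
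\[
\frac{\ord_Es}{m}+\epsilon A(E)\ge\frac{\ord_E\mathfrak b}{k}\qquad\text{for all }E.
\]
Now \eqref{eq-incl} follows from Lemma \ref{lem-lift}(1), with $G=k(M-uF)$, $\gamma=1/(k\epsilon)$, $l=m\epsilon$ and $D=mL_u$.

\emph{Step 4. The upper bound.}
Fix $q\in\Z_{>0}$ and apply \eqref{eq-incl} to the finitely many $u\in\frac1q\Z\cap[0,t]$. For divisible $m$ and all $0\le j\le mt$, we obtain $\cG_m^j\subset\cF^{j-m/q-2g}H^0(Z,mL_Z)$. Hence
\[
h^0(\cX,m\cL)\le\sum_{0\le j\le m\lambda_{\max}}\dim\cF^jH^0(Z,mL_Z)+\Bigl(\frac mq+2g\Bigr)h^0(Z,mL_Z).
\]
Lemma \ref{lem-count} gives $y\le V_{\lambda_{\max}}(L)+Nv/q$. Letting $q\to\infty$ proves \eqref{eq-upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-slope}]
Adding a rational multiple of $F$ to $L$ shifts $t$ and $\tau$ but changes neither inequality. So we may assume that $L$ is ample and $t>0$. By continuity we may take $t\in\Q$.

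Let $t<\tau$. Since $M^{\NA}\ge0$, Proposition \ref{prop-tc} gives
\[
V_t(L-\epsilon K)-\epsilon^2\le\Bigl(1-\frac{\epsilon n\kappa}{N}\Bigr)^NV_t(L)
\]
for small rational $\epsilon>0$. The two sides agree at $\epsilon=0$. Comparing their derivatives, we find
\[
N\bigl(K\cdot L^n-\langle L_t^n\rangle\cdot K\bigr)\ge n\kappa\bigl(L^N-\vol(L_t)\bigr).
\]
This is \eqref{eq-slope}.

Next fix a rational $t>\tau$. For small $\epsilon$ we have $V_t(L-\epsilon K)=(L-\epsilon K)^N$. The test configurations of Proposition \ref{prop-tc} then satisfy
\begin{equation}\label{eq-unif}
(L-\epsilon K)^N-\epsilon^2\le y\Bigl(1-\frac{\epsilon n\kappa}{N}-\frac{\epsilon\sigma J^{\NA}}{y}\Bigr)^N,\qquad y\le L^N-\vol(L_{\lambda_{\max}}).
\end{equation}
As $\epsilon\to0$, this forces $y\to L^N$ and $\vol(L_{\lambda_{\max}})\to0$. Thus $\liminf\lambda_{\max}\ge\tau$, and so $\liminf J^{\NA}\ge v\tau-L^N/N$. Also $J^{\NA}\le vt$ is bounded. Bound the first factor $y$ in \eqref{eq-unif} by $L^N$, and compare the terms of order $\epsilon$. We get
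\[
NK\cdot L^n-n\kappa L^N\ge N\sigma\liminf J^{\NA}\ge\sigma(Nv\tau-L^N).\qedhere
\]
\end{proof}

\begin{cor}\label{cor-adj}
Suppose that $(Z,\Delta_Z,L_Z)$ is {\rm K}-semistable. Let $a\ge0$ satisfy $\kappa_a:=\kappa+Na/n>0$. Then for every $u\le\tau$,
\[
\deg\CM+aNv(\tau-u)\ge\kappa_a^{-n}\vol(K+aL_u).
\]
\end{cor}

\begin{proof}
By \eqref{eq-norm} with $\sigma=0$, we have $\deg\CM\ge0$. So we may assume that $H=K+aL_u$ is big. For $t<\tau$, write $K=H-aL_t-a(t-u)F$ and put $x=\vol(L_t)$. By \eqref{eq-KT} and Lemma \ref{lem-count},
\[
\langle L_t^n\rangle\cdot K\ge\vol(H)^{1/N}x^{n/N}-ax-av(\tau-u).
\]
Substituting in \eqref{eq-slope}, we obtain
\[
\deg\CM+aNv(\tau-u)\ge N\vol(H)^{1/N}x^{n/N}-n\kappa_ax.
\]
As $t$ runs over $(-\infty,\tau)$, the number $x$ takes every positive value. Choose $x=\kappa_a^{-N}\vol(H)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-sharp}]
The first assertion is Corollary \ref{cor-adj} with $a=0$. For the second, restrict the family to the normalization $C$ of a curve in $S$. It suffices to show that $\vol(D)\ge D^N$ for every divisor $D$ which is nef over $C$. By continuity we may assume that $D$ is ample over $C$. Then $H^i(X_C,mD)=0$ for $i\ge2$ and $m\gg0$, so $h^0(mD)\ge\chi(mD)$, and the inequality follows.
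\end{proof}

\section{Bigness and ampleness of the CM line bundle}

We now bound the right side of Corollary \ref{cor-adj} from below. The twist $u$ depends on the curve, so the estimate must be uniform in $u$. Compare \cite[\S\S6--7]{XZ} and \cite[\S5]{Hat}.

\begin{prop}\label{prop-var}
Let $\pi\colon(X,\Delta,L)\to S$ be a polarized klt family with $S$ projective. Let $a\in\Q_{>0}$ and $H=K_{X/S}+\Delta+aL$. Assume one of the following.
\begin{enumerate}[\rm(i)]
\item $H_s$ is ample for very general $s$, and $\pi$ has maximal variation.
\item $H_s$ is big for very general $s$, and $\pi$ has maximal birational variation.
\end{enumerate}
After replacing $S$ by a smooth projective birational model, there is an ample $\Q$-divisor $B$ on $S$ with the following property. Let $\iota\colon C\to S$ be a morphism from a smooth projective curve whose image contains a very general point, and let $u$ be $a$-admissible for $X_C\to C$. Then
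\[
\vol(H_C-auF)\ge\deg\iota^*B.
\]
\end{prop}

\begin{proof}
\emph{Step 1. Vector bundles on $S$.}
The section ring of $H$ on the generic fiber is finitely generated \cite{BCHM}. Choose $r$ such that $rH$ is Cartier, $r\Delta$ is integral, and the section ring of $rH$ on the generic fiber is generated in degree one. Group the components of $\Delta$ by their coefficients into reduced divisors $\Delta_1,\dots,\Delta_p$. For general $s$, the system $|rH_s|$ is birational, and it is an embedding in case (i). Choose $d$ such that, for general $s$, the image of $X_s$ is cut out by forms of degree $d$. In case (i) we require the same of each $\Delta_{i,s}$.

For $j=1,d$, there is a map of vector bundles on $S$ whose kernel computes $\pi_*\cO_X(jrH)$ after any base change. After blowing up $S$, its generic kernel extends to a subbundle $\cW_j$. Then $\cW_j=\pi_*\cO_X(jrH)$. Moreover $\iota^*\cW_j=\pi_{C*}\cO(jrH_C)$ for all $\iota$ as in the statement, since the two are saturated subsheaves with the same generic fiber.

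After blowing up further, $S$ is smooth and the generic fiber of $\pi_*\cO_X(drH-\Delta_i)$ extends to a subbundle $\mathcal I_i\subset\cW_d$. Put $\mathcal I_0=0$ and $\mathcal Q_i=\cW_d/\mathcal I_i$. The maps $\Sym^d\cW_1\to\mathcal Q_i$ are generically surjective. Let $w=\rk\cW_1$, $\mathcal Q=\bigoplus_{i=0}^p\mathcal Q_i$ and $q=\rk\mathcal Q$. Fix an ample line bundle $B_0$ on $S$.

\emph{Step 2. The ampleness lemma.}
We claim that for some $k>0$ there is a nonzero map
\begin{equation}\label{eq-amp}
\Sym^{kdq}(\cW_1^{\oplus w})\to(\det\mathcal Q)^{\otimes k}\otimes B_0^{-1}.
\end{equation}
Let $\beta\colon\mathbf V\to S$ be the total space of $\cW_1^{\oplus w}$. A frame of $\cW_1$ at a general point makes each $\mathcal Q_i$ a quotient of $\Sym^d\C^w$. This defines a rational map $\phi\colon\mathbf V\dashrightarrow\mathbf G$ to a product of Grassmannians. Let $\Sigma\subset S\times\mathbf G$ be the closure of the image of $(\beta,\phi)$.

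Suppose that frames over general points $s$ and $s'$ have the same image in $\mathbf G$. Then $X_s$ and $X_{s'}$ have the same image in $\PP^{w-1}$, so they are birational. In case (i) we even get an isomorphism of pairs which preserves $H$, and hence $L$. By the hypothesis on variation, $\Sigma\to\mathbf G$ is therefore generically finite onto its image. So $\cO_{\mathbf G}(k)\otimes B_0^{-1}$ has a nonzero section on $\Sigma$ for some $k$, where $\cO_{\mathbf G}(1)$ is the Pl\"ucker line bundle.

On the normalized graph of $\phi$, the maps $\Sym^d\C^w\to\beta^*\mathcal Q_i$ factor through the tautological quotients. This gives a nonzero map $\phi^*\cO_{\mathbf G}(1)\to\beta^*\det\mathcal Q$. We obtain a nonzero section of $\beta^*((\det\mathcal Q)^{\otimes k}\otimes B_0^{-1})$ on the graph, and it descends to $\mathbf V$. It is homogeneous of degree $kdq$ along the fibers of $\beta$, so it gives \eqref{eq-amp}.

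\emph{Step 3. Restriction to curves.}
Let $\iota$ and $u$ be as in the statement. A cover of $C$ totally ramified over $p_0$ multiplies $u$ and both sides of the desired inequality by its degree, and it preserves admissibility. So we may assume that $rau\in\Z$. Put $H'=H_C-auF$ and
\[
\cW_j'=\iota^*\cW_j(-jrau\,p_0)=\pi_{C*}\cO(jrH').
\]
Let $\mathcal I_i'$ and $\mathcal Q_i'$ be the corresponding subbundles and quotients of $\cW_d'$. Apply Lemma \ref{lem-lift}(2) with $G=k'(L_C-uF)$ and $\gamma=a/k'$, for $k'$ divisible. It shows that $\pi_{C*}\cO(jrH')$ is nef for all $j\ge1$, and that each $\mathcal I_i'$ is nef.

The map \eqref{eq-amp} restricts to a nonzero map on $C$, and the twist changes its two sides by the same line bundle. Since $\cW_1'$ and the $\mathcal I_i'$ are nef,
\begin{equation}\label{eq-deg}
\deg\iota^*B_0\le k\sum_{i=0}^p\deg\mathcal Q_i'\le k(p+1)\deg\cW_d'.
\end{equation}

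Put $h=\deg\cW_d'/(dr\rk\cW_d)\ge0$. The maximal destabilizing subbundle $\cE\subset\cW_d'$ is semistable of slope at least $drh$. Thus $(\Sym^m\cE)(-\lfloor mdrh\rfloor p_0)$ is nef. Since $\Sym^m\cE$ maps nontrivially to $\pi_{C*}\cO(mdrH')$, the divisor $mdrH'-(\lfloor mdrh\rfloor-2g)F$ has a nonzero section. Hence $H'-hF$ is pseudo-effective.

On the other hand, Riemann--Roch for the nef bundles $\pi_{C*}\cO(jrH')$ gives $\vol(H'+hF)\ge Nh\vol(H_s)$, with $s$ very general. Writing $2H'=(H'-hF)+(H'+hF)$, we obtain
\[
\vol(H')\ge2^{-N}Nh\vol(H_s).
\]
By \eqref{eq-deg}, a small positive multiple $B$ of $B_0$, independent of $\iota$ and $u$, has the required property.
\end{proof}

\begin{thm}\label{thm-big}
Let $\pi\colon(X,\Delta,L)\to S$ be a polarized klt family of maximal variation with $S$ projective. If a very general fiber is {\rm K}-semistable and satisfies {\rm(a)} or {\rm(b)} of Theorem \ref{thm-main}, then $\CM$ is big.
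\end{thm}

\begin{proof}[Proof of Theorems \ref{thm-big} and \ref{thm-bir}]
Let $\alpha$ be the $\alpha$-invariant of a very general fiber. In case (a), and in Theorem \ref{thm-bir}, choose a rational $a\in(0,\alpha]$ so close to $\alpha$ that Proposition \ref{prop-var} applies, and put $c=0$. In case (b), choose any rational $a>0$ for which $K_{X/S}+\Delta+aL$ is $\pi$-ample. Take $\sigma>0$ such that very general fibers satisfy $M^{\NA}\ge\sigma J^{\NA}$, and put $c=a(2a/\alpha)^n/\sigma$.

Replace $S$ by the model of Proposition \ref{prop-var}, which does not affect bigness. Let $\iota\colon C\to S$ pass through a very general point. For the family $X_C\to C$, Lemma \ref{lem-adm} and \eqref{eq-norm} give
\[
aNv(\tau-\tau_a)\le c\deg\iota^*\CM.
\]
Apply Corollary \ref{cor-adj} and Proposition \ref{prop-var} to $a$-admissible numbers $u$ tending to $\tau_a$. We obtain
\[
(1+c)\deg\iota^*\CM\ge\kappa_a^{-n}\deg\iota^*B.
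\]
Here $\kappa_a>\kappa+a>0$, because $K_{X_s}+\Delta_s+aL_s$ is big. The constants do not depend on $\iota$. By \cite{BDPP}, the class $(1+c)\CM-\kappa_a^{-n}B$ is pseudo-effective, so $\CM$ is big.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Let $V\subset S$ be a subvariety of positive dimension. The pullback of the family to a resolution of $V$ has maximal variation, so $\CM|_V$ is big by Theorem \ref{thm-big}. Taking $V$ to be a curve shows that $\CM$ is nef. Hence $\CM^{\dim V}\cdot V>0$ for every $V$, and the Nakai--Moishezon criterion applies. The last assertion holds because $\alpha>0$.
\end{proof}

\section{Optimality of the hypotheses}

In this section we prove Theorem \ref{thm-ex}. The fibers will be toric surfaces with non-toric boundaries.

\subsection{A criterion for K-semistability}
For a $\Q$-line bundle $\Xi$ on $Z$ and a test configuration $(\cX,\cL)$, put
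\[
\cJ^\Xi=\Xi\cdot\cL^n-\frac{n\,\Xi\cdot L_Z^{n-1}}{Nv}\cL^N,
\]
computed on a model dominating $Z\times\PP^1$. By \cite[\S7]{BHJ}, $M^{\NA}=H^{\NA}_{\Delta_Z}+\cJ^{K_Z+\Delta_Z}$. Here $H^{\NA}_{\Delta_Z}$ is the integral of $A_{(Z,\Delta_Z)}$ against the Monge--Amp\`ere measure of $(\cX,\cL)$, a positive measure independent of $\Delta_Z$.

For smooth $Z$, put $\Psi=H_0^{\NA}+\cJ^\Xi$. Suppose that $0<a<1$ and
\begin{equation}\label{eq-crit}
K_Z+\Delta_Z\equiv a\Xi,\qquad\bigl(Z,\tfrac1{1-a}\Delta_Z\bigr)\text{ is lc}.
\end{equation}
Then $A_{(Z,\Delta_Z)}\ge aA_{(Z,0)}$. So $(Z,\Delta_Z)$ is klt and $M^{\NA}\ge a\Psi$. To check that $\Psi\ge0$, we use a twisted variant of the toric arguments of \cite{Don,ZZ}.

\begin{lem}\label{lem-toric}
Let $Z$ be a smooth projective toric variety and let $\Xi-K_Z$ be nef. If $\Psi\ge0$ on toric test configurations for $(Z,L_Z)$, then $\Psi\ge0$ on all test configurations.
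\end{lem}

\begin{proof}
Fix $\eta\in\Q_{>0}$. Choose K\"ahler forms $\omega\in c_1(L_Z)$ and $\chi\in c_1(\Xi-K_Z+\eta L_Z)$ invariant under the compact torus. Let $\mathcal K=\mathrm{Ent}+\cJ_{\chi-\mathrm{Ric}\,\omega}$ be the twisted K-energy. Its slope along a ray attached to a test configuration is $\Psi+\eta\cJ^{L_Z}$ \cite{BHJ2}. As $\eta$ is arbitrary, it suffices to bound $\mathcal K$ from below.

By \cite[Theorem 1.2]{BDL}, $\mathcal K$ extends to a convex lower semicontinuous function on the complete CAT(0) space $\cE^2$ of finite energy potentials. A nonempty sublevel set is closed, convex and invariant, so it contains a fixed point of the compact torus. Such a point is a limit of smooth invariant K\"ahler potentials along which $\mathcal K$ converges, by the construction of \cite[Theorem 3.2]{BDL} with invariant densities. So we need only consider smooth invariant potentials.

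Such a potential is a convex function of the variables $\log|z_i|^2$. Its Legendre transform $u$ is a continuous convex function on the moment polytope $P$. Rational piecewise linear convex functions on $P$ correspond to toric test configurations, and for these
\[
H_0^{\NA}(u)=n!\int_PA(\nabla u).
\]
Here $A$ is linear on the cones of the outer normal fan and equals $1$ on the primitive normals. Both $H_0^{\NA}$ and the functionals $\cJ^\bullet$ extend to continuous convex functions by uniform approximation, under which the gradients converge in $L^1$. Thus $\Psi(u)\ge0$.

With support functions as reference metrics, the complex and the non-Archimedean mixed energies are the same real Monge--Amp\`ere integrals. A smooth reference metric is at bounded distance from the support function. Therefore
\[
\cJ_{\chi-\mathrm{Ric}\,\omega}=\cJ^{\Xi+\eta L_Z}(u)+O(1)
\]
uniformly in $u$. In logarithmic coordinates, $\omega^n$ has density comparable to $e^{-A}$. So $\int e^{(1-\epsilon)A}\omega^n<\infty$ for $0<\epsilon<1$, and Jensen's inequality gives $\mathrm{Ent}\ge(1-\epsilon)H_0^{\NA}(u)-C_\epsilon$. Altogether,
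\[
\mathcal K\ge(1-\epsilon)\Psi(u)+\epsilon\cJ^\Xi(u)+\eta\cJ^{L_Z}(u)-C'_\epsilon.
\]
Finally, $|\cJ^\Xi|\le C\cJ^{L_Z}$. Indeed, normalize $\lambda_{\max}=0$. Then $D\cdot\cL^n\le0$ for nef $D$ on $Z$, while $|L_Z\cdot\cL^n|$ and $|\cL^N|$ are bounded by multiples of $\cJ^{L_Z}$ \cite[Proposition 7.8]{BHJ}. Taking $\epsilon\le\eta/C$ completes the proof.
\end{proof}

\subsection{Three toric surfaces}
On $\mathbb F_1$, let $E$ be the $(-1)$-curve, $\ell$ the pullback of a line, and $f=\ell-E$. Let $Z'$ be the blow-up of $\PP^1\times\PP^1$ at one point, with rulings $f,f'$ and exceptional curve $e$. Consider the following data, where $\Xi=K_Z+T$.
\[
\begin{array}{c|c|c|c|c|c|c}
&Z&L_Z&T&\Xi&b&p(x)\\\hline
\mathrm{I}&\mathbb F_1&4\ell-E&12f+5\ell&14\ell-11E&4&x\\
\mathrm{II}&\mathbb F_1&2\ell-E&12f+\ell&10f-E&2&x\\
\mathrm{III}&Z'&2f+3f'-e&12f+3f'&10f+f'+e&4&\min(x,2)
\end{array}
\]
In each case $T$ is nef and $\Xi\cdot L_Z=3L_Z^2$. The moment polygon is
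\[
P=\{(x,y)\mid1\le x\le b,\ 0\le y\le p(x)\}.
\]
The cubic in the next proof is the momentum profile of a Calabi ansatz metric with a cusp; compare \cite{Sz}.

\begin{lem}\label{lem-three}
In all three cases, $\Psi\ge0$ on all test configurations.
\end{lem}

\begin{proof}
By Lemma \ref{lem-toric}, it suffices to treat the toric test configuration of a rational piecewise linear concave function $G>0$ on $P$. For a nef class $D$ with polygon $P_D$ and a convex polygon $Q\subset P$, put $D\cdot Q=\frac{d}{ds}\big|_{s=0^+}\mathrm{area}(Q+sP_D)$. The toric intersection formulas give
\begin{equation}\label{eq-toric}
\tfrac12\Psi=\int_0^{\max G}m(\{G\ge t\})\,dt,\qquad m(Q)=T\cdot Q-|Q\cap\partial P|-6\,\mathrm{area}(Q),
\end{equation}
where $|\cdot|$ is lattice length.

Let $I=[x_-,x_+]$ be the projection of $Q$ to the $x$-axis, and let $w(x)$ be the length of its vertical slice at $x$. Then $f\cdot Q=|I|$ and $|Q\cap\partial P|\le2|I|+w(1)+w(b)$. Hence
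\[
m(Q)\ge\int_I(10-6w)\,dx-w(1)-w(b)+(T-12f)\cdot Q.
\]
We claim that
\begin{equation}\label{eq-claim}
\int_{I\cap[2,b]}(6w-10)\,dx+w(b)\le(T-12f)\cdot Q.
\end{equation}
In case III we have $w\le2$, so $6w-10\le w\le f'\cdot Q$, and \eqref{eq-claim} follows. In cases I and II, put $c=\min_Qy+\min_Q(x-y)\ge0$. Then $h:=\ell\cdot Q=x_+-c$, and on $I$ we have $w(x)\le x-c\le hx/x_+$. In particular $w(b)\le h$, which settles case II. In case I we may assume that $x_+\ge2$. On $I\cap[2,4]$ we have $6w-10\le(6x-10)w/x$. So the integral in \eqref{eq-claim} is at most $h(3x_+-10+8/x_+)\le4h$. This proves the claim.

Since $w\le x$, we obtain $m(Q)\ge\int_{I\cap[1,2]}(10-6x)\,dx-\mathbf 1_I(1)$. The function $\hat G(x)=\max_yG(x,y)$ is concave. Integrating in $t$ and then by parts gives
\[
\tfrac12\Psi\ge\int_1^2(10-6x)\hat G\,dx-\hat G(1)=-\int_1^2(x-1)(2-x)^2\,\hat G''\ge0.\qedhere
\]
\end{proof}

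\subsection{The families}
\begin{proof}[Proof of Theorem \ref{thm-ex}]
Throughout, $S=\PP^1$.

(1) We use case I. Take a general curve $\Theta\in|39\ell-27E|$, and let $f_s$ be the fiber of $\mathbb F_1\to\PP^1$ over $s$. On $\mathbb F_1\times S$ consider the boundaries
\[
\Delta_s=\tfrac12E+\tfrac14(\Theta+f_s).
\]
Then $K_Z+\Delta_s\equiv\frac12\Xi$ is ample. The divisor $2\Delta_s$ is the average of the lc boundaries $E+\Theta$ and $E+f_s$. So \eqref{eq-crit} holds with $a=\frac12$, and every fiber is klt and K-semistable by Lemma \ref{lem-three}. The family is not isotrivial, because $\mathrm{Aut}(\mathbb F_1,\Theta)$ is finite.

The function $G=\min(x,2)$ gives a deformation to the normal cone of $E$, which is not a product. By \eqref{eq-toric}, it has $\frac12\Psi=\int_1^2(3t^2-10t+8)\,dt=0$. Its Monge--Amp\`ere measure is supported on $\ord_E$ and the trivial valuation, where $A_{(Z,\Delta_s)}=\frac12A_{(Z,0)}$. Hence $M^{\NA}=0$, and no fiber is K-polystable.

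(2) Let $X\to\PP^1\times S$ be the $\PP^1$-bundle compactifying the total space of $\cO(1,1)$. Let $E$ be the section at infinity and $\ell_0$ the zero section. Let $\ell_1$ be the graph of a section of $\cO(1,1)$ whose zero divisor is the diagonal. Write $\ell$ for the class of $\ell_0$, and $f$ for the pullback of a point of the first factor. Let $\Phi$ be a sum of ten distinct members of $|f|$, and put
\[
L=\ell+f,\qquad\Delta=\tfrac{19}{20}E+\tfrac12(\ell_0+\ell_1)+\tfrac14\Phi.
\]
As $K_{X/S}=-2f-E-\ell$, we have $K_{X/S}+\Delta\equiv\frac1{20}(10f-E)$. The fibers are as in case II. On each fiber, $\frac{20}{19}\Delta$ is a convex combination of the simple normal crossing divisors $E+\ell_0+\ell_1$, $E+\Phi$ and $E$. So \eqref{eq-crit} holds with $a=\frac1{20}$, and all fibers are klt and K-semistable.

On $X_s$, the point $\ell_0\cap\ell_1$ lies over $s\in\PP^1$. An isomorphism of fibers preserves the ten points under $\Phi$, so the family is not isotrivial. We have $L^3=5$, $f\cdot L^2=1$, $E\cdot L^2=0$, $\ell\cdot L^2=4$ and $\kappa=\frac3{20}$. Hence
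\[
\deg\CM=\tfrac1{20}(3\cdot10-2\cdot3\cdot5)=0.
\]

On a fiber, $K_{X_s}+\Delta_s+\frac1{20}L_s\equiv\frac35f$ is nef. So it remains to show that $\alpha\ge\frac1{20}$. Write $D\in|L_s|_\Q$ as $tE+D'$, with $E\not\subset\mathrm{Supp}\,D'$. Then $t\le L_s\cdot f=1$ and $D'\cdot E=1+t\le2$. By inversion of adjunction, $(X_s,E+\frac14\Phi+\frac1{20}D')$ is lc near $E$. Since $L_s$ is very ample, $D'$ has multiplicity at most $L_s^2=3$ at every point. Away from $E$, the divisor $\Delta_s+\frac1{20}D$ is therefore a convex combination of the lc boundaries $\ell_0+\ell_1$, $\Phi$ and $\frac15D'$. Thus $(X_s,\Delta_s+\frac1{20}D)$ is lc.

(3) Let $X$ be the blow-up of $\PP^1\times\PP^1\times S$ along the curve $\{(s,0,s)\}$, with exceptional divisor $e$. Let $f$ and $f'$ be the pullbacks of points of the first and second factors. Let $E\sim f'-e$ be the strict transform of $\PP^1\times\{0\}\times S$. Take sums $\Phi$ of $14$ general members of $|f|$ and $\Phi'$ of $4$ general members of $|f'|$. Put
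\[
L=2f+3f'-e,\qquad\Delta=\tfrac12(E+\Phi+\Phi').
\]
Then $K_{X/S}+\Delta\equiv\frac12(10f+f'+e)$, which is big on every fiber. The divisor $2\Delta_s$ is reduced with simple normal crossings for every $s$. So we are in case III, \eqref{eq-crit} holds with $a=\frac12$, and all fibers are klt and K-semistable.

An isomorphism $(X_s,\Delta_s)\cong(X_{s'},\Delta_{s'})$ induces an automorphism of $\PP^1$ which preserves the $14$ points and sends $s$ to $s'$. So the family is not isotrivial. From $e^3=-2$, $f\cdot e^2=-1$ and $f'\cdot e^2=0$, we get $L^3=-4$ and $(10f+f'+e)\cdot L^2=-8$. Since $\kappa=\frac32$,
\[
\deg\CM=\tfrac12\bigl(3\cdot(-8)-2\cdot3\cdot(-4)\bigr)=0.
\]

(4) Take $(X,L)$ as in (2), and put $\Delta=\frac34(E+\ell_0+\ell_1)+\frac14\Phi$, where $\Phi$ is now a sum of $56$ distinct members of $|f|$. The fibers are klt, and the family is not isotrivial. The class $K_{X/S}+\Delta\equiv12f+\frac12\ell-\frac14E$ is $\pi$-ample, and $\kappa=\frac{17}4$. Hence $\deg\CM=3\cdot14-2\cdot\frac{17}4\cdot5=-\frac12$.
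\end{proof}

\end{document}
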